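\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{subsection}

\newcommand\kk{\Bbbk}
\newcommand\Se{\mathbb S}
\newcommand\TS{\mathrm{TS}}
\newcommand\sym{\mathrm{sym}}
\newcommand\ot{\otimes}
\newcommand\eps{\epsilon}
\newcommand\fL{\mathfrak L}
\newcommand\fV{\mathfrak V}
\newcommand\fs{\mathfrak s}
\newcommand\fm{\mathfrak m}
\newcommand\fa{\mathfrak a}
\newcommand\fb{\mathfrak b}
\newcommand\cK{\mathcal K}
\newcommand\cM{\mathcal M}
\newcommand\cE{\mathcal E}
\newcommand\lsl{\mathfrak{sl}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Hom}{Hom}

\begin{document}

\title[Integrable representations and free Jordan algebras]{Integrable representations of Tits--Kantor--Koecher algebras and the growth of free Jordan algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the integrable representations with bounded weights of the $\mathrm A_1$-graded Lie algebra of a unital Jordan algebra $J$. Its Seligman--Chari--Pressley algebras are symmetric tensor algebras of the special universal envelope of $J$, up to an error coming from PI quotients of $J$. For finitely generated $J$ we classify the irreducible representations of every level and dimension.

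As an application, the free Jordan algebra on $d$ generators is a subdirect product of the free special Jordan algebra and a PI algebra. Hence its nil radical is nilpotent, and its component of degree $\nu$ has dimension $\frac12(d^\nu+d^{\lceil \nu/2\rceil})$ up to an error bounded by a polynomial in $\nu$.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Two lines of work meet in this paper. The first is the representation theory of root-graded Lie algebras. Building on work of Seligman \cite{Sel} and of Chari and her collaborators \cite{CP,CFK}, Manning, Neher and Salmasian \cite{MNS} attach to a root-graded Lie algebra $L$ and a dominant weight $\lambda$ the Seligman--Chari--Pressley algebra $\Se^\lambda$. Its modules are the $\lambda$-weight spaces of the integrable $L$-modules with weights bounded by $\lambda$. They compute $\Se^\lambda$ for map algebras and, for certain weights, for $\lsl_n(A)$ with $n\ge3$, and they ask for its structure in the other types.

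The basic case is type $\mathrm A_1$: for every reduced root system, $\Se^\lambda$ is generated by homomorphic images of algebras of this type \cite[4.12]{MNS}. The $\mathrm A_1$-graded Lie algebras are the central coverings of the Tits--Kantor--Koecher algebras of unital Jordan algebras $J$. Passing to the universal covering, one obtains an algebra $\Se^n(J)$ for each level $n\in\mathbb N$. The algebra $R=\Se^1(J)$ is the special universal envelope of $J$, and the $\Se^2(J)$-modules are the unital Jordan bimodules. For finite-dimensional $J$ these two levels are treated in \cite{Jac,KS}. Lau and Mathieu \cite{LM1,LM2} give a presentation of $\Se^n(J)$ for all $J$ and $n$, and prove finiteness theorems for Weyl modules. To our knowledge the irreducible modules have not been determined for general finitely generated $J$, even for $n=2$.

The second line is the structure theory of Jordan algebras. By Zelmanov's theorem \cite{Zel}, a prime nondegenerate Jordan algebra either satisfies a polynomial identity or is built from an associative algebra. The theorem does not see radicals, and the free Jordan algebra on $d\ge3$ generators has remained poorly understood. Kashuba and Mathieu \cite{KM} conjectured a formula for its graded dimension, which turned out to be false \cite{DH}, see also \cite{LM2}.

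We prove a form of Zelmanov's dichotomy for representations of all levels. It needs no primeness or nondegeneracy assumption. Write $\TS^n(R)$ for the algebra of symmetric tensors in $R^{\ot n}$. We obtain the following.

\smallskip
(a) Theorem \ref{thm:main}: \emph{the kernel of the comultiplication $\Se^n(J)\to R\ot\Se^{n-1}(J)$ is a union of modules over PI quotients of $J$.} The theorem also bounds the image of $\Se^n(J)$ in $\TS^n(R)$ from below. In particular (Corollary \ref{cor:iso}), \emph{if $J$ has no nonzero PI quotient, then for all $n$}
\[ \Se^n(J)\cong\TS^n(R). \]

(b) Theorem \ref{thm:class}: \emph{if $J$ is finitely generated and the base field is uncountable and algebraically closed, the irreducible $\Se^n(J)$-modules are exactly the tensor products $N'\ot N''$, and the factors are unique.} Here $0\le a\le n$, the module $N'$ is an irreducible $\TS^a(R)$-module of infinite type (\ref{def:inf}), and $N''$ is a finite-dimensional evaluation module of level $n-a$. For $n=2$ this classifies the irreducible Jordan bimodules. The theorem also applies to Lie algebras graded by $\mathrm A_{2m-1}$, $\mathrm B_m$, $\mathrm C_m$, $\mathrm D_m$ or $\mathrm E_7$, see \ref{ex:class}.

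\smallskip
(c) Theorem \ref{thm:free} and Corollary \ref{cor:free}: \emph{the free Jordan algebra $J$ on $d$ generators is a subdirect product of the free special Jordan algebra and a PI algebra. Its nil radical is nilpotent, and there is a constant $\gamma=\gamma(d)$ such that its homogeneous components satisfy}
\[ \dim J_\nu=\tfrac12\bigl(d^\nu+d^{\lceil\nu/2\rceil}\bigr)+O(\nu^\gamma). \]

The proof starts from a classical fact: for an idempotent of $J$, the Peirce $0$-space acts on the Peirce $\frac12$-space by an associative specialization \cite{Jac}. Given enough idempotents, this splits a factor of level $1$ off any module. A general $J$ has no idempotents. We produce them by localizing multilinear expressions over the highest weight algebras of the current algebra $\lsl_2\ot\kk[t]$, and then we glue the local formulas.

The commuting variables in this argument go back to Formanek's central polynomials \cite{For}. The idea of using many spectral values of one element to avoid finitely many variables is Zelmanov's. The tetrad-eating ideals of \cite{Zel,MZ} and their application to Jordan homomorphisms \cite{Mar} are the predecessors of (a). Our proof of (a) does not use the structure theory. For (b) and (c) we use known theorems on finitely generated Jordan PI algebras, stated in \ref{PIfacts}.

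\smallskip
\emph{Outlook.} We do not treat the remaining root systems, in particular the non-reduced ones. We also do not classify the irreducible modules when $J$ is not finitely generated, and we do not determine the best exponent $\gamma$.

\smallskip
Section \ref{sec:S} introduces the algebras $\Se^n(J)$, and Section \ref{sec:LG} proves a local-global principle for multilinear identities. Section \ref{sec:split} contains the main construction. Sections \ref{sec:str}, \ref{sec:irr} and \ref{sec:free} prove (a), (b) and (c).

\subsection*{Notation and conventions}
The base field $\kk$ is algebraically closed of characteristic $0$. Jordan algebras are unital, with product $a\circ b$ and triple product $\{abc\}$, normalized so that in an associative algebra $a\circ b=\frac12(ab+ba)$ and $\{abc\}=abc+cba$.

A Jordan polynomial is \emph{essential} if it is nonzero in the free special Jordan algebra. A Jordan algebra is \emph{PI} if it satisfies an essential identity. We call an ideal $I\subset J$ \emph{large} if $J/I$ is PI. Ideals of finite codimension are large.

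For an associative algebra $B$ and $u\in B$ we put $\sym_n(u)=\sum_i1\ot\cdots\ot u\ot\cdots\ot1\in\TS^n(B)$. The space $\TS^n(B)$ is spanned by the $u^{\ot n}$. By Newton's formulas, $u^{\ot n}$ is a polynomial in the $\sym_n(u^j)$, $j\ge1$ \cite[1.2]{MNS}.

\section{The algebras $\Se^n(J)$}\label{sec:S}

Throughout, $J$ is a Jordan algebra. We recall the objects to be studied and prove a finiteness lemma.

\subsection{The Lie algebra $L(J)$}
Let $L=L(J)$ be the universal central extension of the Tits--Kantor--Koecher algebra of $J$, see \cite{AG} or \cite[\S2]{LM1}. It is spanned by elements $e(a),f(a),h(a)$, linear in $a\in J$, and the brackets $[h(a),h(b)]$. We have
\begin{equation}\label{rules}
\begin{gathered}
{[h(a),e(b)]}=2e(a\circ b),\qquad [h(a),f(b)]=-2f(a\circ b),\\
[e(a),f(b)]=h(a\circ b)+\tfrac12[h(a),h(b)],\qquad [[e(a),f(b)],e(c)]=e(\{abc\}).
\end{gathered}
\end{equation}
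Put $e=e(1)$, $f=f(1)$, $h=h(1)$. The eigenspaces of $\ad h$ are $L_2=e(J)\cong J$, $L_0$ and $L_{-2}=f(J)$. The bracket $L_2\ot L_{-2}\to L_0$, $g\mapsto[g]$, is surjective, and its kernel is spanned by the elements
\begin{equation}\label{R0}
[g]\cdot g'+[g']\cdot g,\qquad g,g'\in L_2\ot L_{-2}.
\end{equation}
Indeed, by \cite{AG} the kernel is spanned by the elements $e(a)\ot f-e\ot f(a)$, $e(a)\ot f(a)-e(a^2)\ot f$ and $e(a)\ot f(a^2)-e(a^2)\ot f(a)$. These are combinations of elements \eqref{R0} whose entries are powers of $a$.

A subspace of $J\cong L_2$ is an ideal if and only if it is $L_0$-stable. For an ideal $A$ put $L_0^A=[e(A),f(J)]=[e(J),f(A)]$ and $L^A=f(A)\oplus L_0^A\oplus e(A)$. Then $L(J/A)=L/L^A$.

\subsection{Definition (Level, Seligman--Chari--Pressley algebra)}\label{def:S}
An $L$-module $V$ has \emph{level $n$} if $h$ acts diagonalizably with eigenvalues in $\{n,n-2,\dots,-n\}$. We call the weight space $V_n$ its \emph{top}.

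Let $U=\mathrm U(L_0)$, with its standard filtration $U_c$. For $a_i\in L_2$ and $b_i\in L_{-2}$, moving the $a_i$ to the right gives
\[ a_0\cdots a_n\,b_0\cdots b_n\equiv\kappa_n(a_0,\dots,a_n;b_0,\dots,b_n)\mod \mathrm U(L)L_2 .\]
Here $\kappa_n$ is a universal multilinear expression. It is a combination of products of at most $n+1$ brackets $[a',b']$, where $a'$ and $b'$ are Lie monomials of weights $2$ and $-2$. The same congruence holds in any graded Lie algebra $\fL_{-2}\oplus\fL_0\oplus\fL_2$. Therefore
\begin{equation}\label{steps}
\text{$\kappa_n$ annihilates $M_i$ for every graded $\fL$-module $M=M_i\oplus M_{i-2}\oplus\dots\oplus M_{i-2n}$.}
\end{equation}
Let $\cK_n\subset U_{n+1}$ be the span of the values of $\kappa_n$. Then $[L_0,\cK_n]\subset\cK_n$, so $U\cK_n$ is a two-sided ideal. Moreover $\cK_0=L_0$ and $h(h-1)\cdots(h-n)\in\cK_n$. The Seligman--Chari--Pressley algebra is
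\[ \Se^n=\Se^n(J)=U/\bigl(U\cK_n+U(h-n)\bigr). \]
The top of a module of level $n$ is an $\Se^n$-module. Conversely, an $\Se^n$-module $N$ is the top of a universal module $\mathbf{Int}(N)$ of level $n$ \cite[4.3, 4.4]{MNS}. Dividing $\mathbf{Int}(N)$ by its largest submodule with zero top gives a bijection between the irreducible $\Se^n$-modules and the irreducible $L$-modules of level $n$ with nonzero top. Tensor products of modules give comultiplications $\Delta\colon\Se^{n+n'}\to\Se^n\ot\Se^{n'}$.

\subsection{Examples}\label{ex:S}
(a) $\Se^0=\kk$, and $R:=\Se^1$ is the unital special universal envelope of $J$ \cite[\S2]{LM1}. The images of $h(a)$ and $[e(a),f(b)]$ in $R$ are $a$ and $ab$. We write $*$ for the involution of $R$ fixing $J$, and $R_c$ for the image of $U_c$. For an ideal $I$ of $J$, the space $IR=RI$ is an ideal of $R$.

(b) The $\Se^2$-modules are the unital Jordan bimodules, cf.\ \cite{KS}. The top of the adjoint module is $J$.

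(c) $L(\kk[t])=\fs:=\lsl_2\ot\kk[t]$. Its algebra of level $\ell$ is the ring $P_\ell$ of symmetric polynomials in $\xi_1,\dots,\xi_\ell$, where $h\ot t^j$ maps to $\sum_i\xi_i^j$. The global Weyl module $W(\ell)=\mathbf{Int}(P_\ell)$ is a finitely generated $P_\ell$-module \cite{CP,CFK}. Every $x\in J$ defines a homomorphism $\fs\to L(J)$ through $t\mapsto x$.

\subsection{Lemma}\label{lem:fg}
\emph{Let $J$ be generated by $x_1,\dots,x_d$, put $x_0=1$, and let $k\ge d+1$.}

(a) \emph{$L_0^A=\sum_{i=0}^d[e(x_i),f(A)]$ for every ideal $A$.}

(b) \emph{$U_{k+1}=U_k+U_{k-1}\cK_1$. In particular $R=R_{d+1}$.}

(c) \emph{$U\cK_1\cap U_k\subset U_{2k}\cK_1$.}

\begin{proof}
(a) Let $Z$ be the right hand side. It contains $h(A)$. Suppose that $[e(a),f(A)]$ and $[e(c),f(A)]$ lie in $Z$, and let $s=[e(c),f(u)]$ with $u\in A$. Then
\[ [h(a),s]=2[e(a\circ c),f(u)]-2[e(c),f(a\circ u)],\qquad [s,h(a)]=[[s,e(a)],f]+[e(a),[s,f]]\in Z. \]
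Hence the elements $a$ with $[e(a),f(A)]\subset Z$ form a subalgebra, which is $J$.

(b) By (a), $U_{k+1}/U_k$ is spanned by products of $k+1$ elements $[e(x_i),f(b)]$. In each product some $x_i$ occurs twice. Now use $\kappa_1(a,a;b,b')\equiv2[a,b][a,b']$ modulo $U_1$.

(c) By (b) there is a linear projection $\pi\colon U_{k+1}\to U_k$ with $u-\pi(u)\in U_{k-1}\cK_1$. Let $T$ be the tensor algebra of $L_0$, filtered by $T_i$. It acts on $U_k$ by $s\star u=\pi(su)$. Let $\mathcal R\subset T_2$ be the preimage of $\cK_1$. By (b) and the PBW theorem,
\[ T_{k+1}\subset T_k+\textstyle\sum_{i+j\le k-1}T_i\mathcal RT_j. \]
Hence $X=T_k\star\mathcal R\star U_k$ is a $T$-submodule, and it contains $T\mathcal RT\star U_k$. An element $u\in U\cK_1\cap U_k$ has a preimage $\tilde u\in T_k\cap T\mathcal RT$, so $u=\tilde u\star1\in X$. Finally, for $t\in T_{k+2}$ and $u'\in U_k$ we have $t\star u'\equiv tu'$ modulo $U_{2k}\cK_1$. Thus $X\subset U_k\cK_1U_k+U_{2k}\cK_1=U_{2k}\cK_1$.
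\end{proof}

\section{A local-global principle}\label{sec:LG}

In this section we show that a multilinear identity can be checked locally, in the presence of orthogonal idempotents. We use $\fs$, $P_\ell$ and $W(\ell)$ from \ref{ex:S}(c).

\subsection{Definition (Systems and formulas)}
A \emph{system} consists of a Lie algebra $\fL$, on which $\fs$ acts by derivations with level $2$, and of $(\fs\ltimes\fL)$-modules $\fV^1,\dots,\fV^s$ of prescribed levels $\ell_1,\dots,\ell_s$. For example, every $x\in J$ turns $L(J)$ and a family of $L(J)$-modules of these levels into a system.

Fix finitely many symbols, called \emph{arguments}: symbols $y_i$, each ranging over $\fL_2$ or over $\fL_{-2}$, and for each $j$ a symbol $v^j$ ranging over the top of $\fV^j$. There is a free system on these symbols. To construct it, take the free Lie algebra on one copy of $W(2)$ for each $y_i$, take the free module on $W(\ell_j)$ for each $j$, and pass to the largest quotient having the prescribed levels.

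Let $\cM$ be the part of $\fV^1\ot\cdots\ot\fV^s$, for the free system, which is multilinear in the arguments. If $s=0$, let $\cM$ be the multilinear part of $\fL$. We call the elements of $\cM$ \emph{formulas}. They can be evaluated in every system.

The algebra $P_\ell$ acts on the top of any $\fs$-module of level $\ell$. It also acts on $\fL_{-2}$, for $\ell=2$, through $\sum\xi_i^j\mapsto-h\ot t^j$. Let $P$ be the tensor product of these algebras, one for each argument. It acts on $\cM$ by acting on the arguments. Since $\cM$ is a quotient of finitely many copies of the tensor product of the generating Weyl modules, \emph{$\cM$ is a finitely generated $P$-module.}

A maximal ideal $\fm$ of $P$ assigns to each argument of level $\ell$ a multiset of $\ell$ elements of $\kk$. We call these the \emph{sites} of the argument.

\subsection{Split systems}
A system is \emph{split} if $\fs$ acts through $\lsl_2\ot\kk[t]/(g)$ for some $g\ne0$. The roots $\mu$ of $g$ then give orthogonal idempotents $1_\mu\in\kk[t]/(g)$, and hence commuting subalgebras $\lsl_2\ot1_\mu$ with $h=\sum h_\mu$. Their root vectors act nilpotently. So a module of level $\ell$ is a sum of weight spaces with integral weights $\beta=(\beta_\mu)$, and the set of weights is stable under sign changes. Therefore
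\begin{equation}\label{norm}
\textstyle\sum_\mu|\beta_\mu|\le\ell.
\end{equation}
We call $\beta_\mu$ the \emph{$\mu$-weight}. Two consequences will be used repeatedly:
\begin{enumerate}
\item[(S1)] A weight vector in the top which has a negative $\mu$-weight is zero.
\item[(S2)] Two weight vectors of $\fL$ commute if their weights have disjoint supports and both satisfy $\sum|\beta_\mu|=2$.
\end{enumerate}
On the top, $\sum_ig(\xi_i)\xi_i^j$ acts as zero for all $j$. Thus $P_\ell$ acts through an Artinian quotient, at whose points all $\xi_i$ are roots of $g$. At such a point $h_\mu=\sum_i1_\mu(\xi_i)$ takes as its value the multiplicity of $\mu$. Hence the weight space of weight $\beta$ in the top is the generalized eigenspace of $P_\ell$ for the multiset $\beta$. The same holds in $\fL_{-2}$, with $-\beta$ in place of $\beta$.

We say that values of the arguments are \emph{of type $\fm$} if they are weight vectors corresponding in this way to the sites given by $\fm$. Every element of $P\setminus\fm$ acts invertibly on the tensor product of these weight spaces. So the elements of the localization $\cM_\fm$ can be evaluated on arguments of type $\fm$.

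\subsection{Lemma}\label{lem:LG}
\emph{An element of $\cM_\fm$ which vanishes on all arguments of type $\fm$ in all split systems is zero.}

\begin{proof}
We may assume that the element is some $u\in\cM$. Let $\fm_i$ be the component of $\fm$ belonging to the $i$-th argument, $W_i$ its Weyl module, and $r\ge1$. Divide the free system by the relations $\fm_i^rW_i=0$. The modules $W_i/\fm_i^rW_i$ are finite-dimensional, so they are annihilated by an ideal $\lsl_2\ot(g)$ with $g\neq0$. This ideal acts by derivations and hence annihilates the whole quotient system.

So the quotient is split, and its generators are of type $\fm$. Its multilinear part is $\cM/\sum_i\fm_i^r\cM$. Thus $u\in\fm^r\cM$ for all $r$, and Krull's intersection theorem gives $u=0$ in $\cM_\fm$.
\end{proof}

\section{Splitting off a factor of level one}\label{sec:split}

We now consider the universal way of separating a factor of level $1$ from an $\Se^n$-module $N$, $n\ge1$, and we construct linear maps going back to $N$.

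\subsection{The functor $F$}\label{F}
The Lie algebra $L_0$ has two commuting actions on $U\ot N$:
\[ \sigma(s)(r\ot v)=sr\ot v,\qquad \tau(s)(r\ot v)=r\ot sv-rs\ot v. \]
Put
\[ Q_c=U_c\cK_1\ot N+\tau(\cK_{n-1})(U_c\ot N),\qquad Q=\textstyle\bigcup_cQ_c,\qquad F(N)=(U\ot N)/Q. \]
The space $Q$ is stable under $\sigma$ and $\tau$. Each $Q_c$ is stable under $\sigma+\tau$, which is the tensor product of the adjoint action and the action on $N$.

On $F(N)$ the operators $\sigma(h)$ and $\tau(h)$ are diagonalizable, with eigenvalues in $\{0,1\}$ and $\{0,\dots,n-1\}$, and their sum is $n$. Hence $\sigma(h)=1$ and $\tau(h)=n-1$. As $U\ot N=(U\ot U)\ot_UN$, we obtain
\[ F(N)=(R\ot\Se^{n-1})\ot_{\Se^n}N, \]
and the canonical map $N\to F(N)$ is $v\mapsto1\ot v$.

\subsection{Lemma}\label{lem:unif}
\emph{If $J$ has $d$ generators and $k\ge d+1$, then $U\ot N=U_k\ot N+Q$ and $Q\cap(U_k\ot N)\subset Q_{2(k+n)}$.}

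\begin{proof}
By Lemma \ref{lem:fg}(b) we have $U=U_k+U\cK_1$. This gives the first claim, and also $Q=U\cK_1\ot N+\tau(\cK_{n-1})(U_k\ot N)$. The second summand lies in $U_{k+n}\ot N$. Now apply Lemma \ref{lem:fg}(c) with $k+n$ in place of $k$.
\end{proof}

\subsection{Proposition}\label{prop:key}
{\em Let $n\ge1$ and $c\ge0$. There is an essential Jordan polynomial $w=w(x,z_0,\dots,z_{2m})$, linear in each $z_i$, with the following property. For every $J$ and all $x,z_i,b\in J$ there are linear maps
\[ \eps^\ell\colon U_{c+n+2}\to\Se^\ell(J)\qquad(0\le\ell\le n), \]
natural in $J$ and linear in $z_0$, such that $\eps^0=0$ and {\rm(a)--(e)} hold for $1\le\ell\le n$. Here $N$ is any $\Se^\ell$-module, and $\eps(r\ot v)=\eps^\ell(r)v$.
\begin{enumerate}
\item[\rm(a)] $\eps^\ell(1)=[e(w),f(b)]$.
\item[\rm(b)] $\eps(Q_c)=0$. In particular $\eps^1(r)=wbr$ for $r\in U_c$.
\item[\rm(c)] $\Delta\eps^\ell(r)=\eps^1(r)\ot1+1\ot\eps^{\ell-1}(r)$.
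\item[\rm(d)] For the action $s\cdot\psi=s\psi-\psi\tau(s)$ of $L_0$ on linear maps $\psi\colon U\ot N\to N$, the elements of $\cK_1\cdot\eps$ vanish on $U_c\ot N$.
\item[\rm(e)] If $\ell=2$ and $N=L_2$, then for $r\in U_c$, $a,a'\in L_2$ and $b'\in L_{-2}$
\[ \eps(r\ot[[a,b'],a'])=\eps(r[a,b']\ot a')+\eps(r[a',b']\ot a). \]
\end{enumerate}}

\begin{proof}
(I) \emph{The local formulas.} Let $m$ be large, to be specified below. We use the following arguments:
\begin{itemize}
\item[-] $z_0,z_2,\dots,z_{2m}$ of weight $2$, and $z_1,z_3,\dots,z_{2m-1}$ and $b$ of weight $-2$;
\item[-] the letters $a_i,b_i$ of a word $r=[a_1,b_1]\cdots[a_k,b_k]$, where $k\le c+n+2$;
\item[-] a vector $v$ in the top of a module $\fV$ of level $\ell$.
\end{itemize}
For $A\in\fL$ let $A^r=[\cdots[A,[a_1,b_1]],\dots,[a_k,b_k]]$ denote the right adjoint action of $r$. Put $\zeta_0=z_0$ and $\zeta_i=[z_{2i},z_{2i-1}]$. Let $\zeta_{i',i}=[\zeta_{i'},[\cdots[\zeta_{i+1},\zeta_i]]]$ and $\omega=\zeta_{m,0}$. For $0\le j\le m-2$ define $p_j=\zeta_{j,0}\in\fL_2$, $q_j=\zeta_{m,j+1}\in\fL_0$, and the formula
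\begin{equation}\label{Ej}
E_j(r\ot v)=q_j\,[p_j,b]^r\,v-p_j\,[q_j,b]^r\,v .
\end{equation}
Its values lie in the top of $\fV$.

Let $D\in P$ be the product of the discriminants of the sites of the $z_i$ and of the resultants of the sites of $z_i$ and $z_{i'}$ for $|i-i'|\ge2$. Thus $D\ne0$ at a point means that each $z_i$ has two distinct sites, and that only consecutive $z_i$ can share a site. The polynomial $D$ involves only the $z_i$.

Let $\varphi_j\in P$ be the product of the resultants of $z_{2j}$ and of $z_{2j+1}$ with all arguments other than the $z_i$. Call $j$ \emph{free} at a point if $\varphi_j\ne0$ there. Where $D\ne0$, a site belongs to at most two of the $z_i$. So if the other arguments have fewer than $(m-1)/2$ sites in total, some $j$ is free. Only finitely many lists of arguments, depending on $n$ and $c$, will occur. We choose $m$ large enough for all of them.

\smallskip
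(II) \emph{Independence of $j$.} Consider a split system and arguments of a type at which $D\ne0$. We claim that $E_j$ has the same value for all free $j$.

Suppose first that some $z_i$ and $z_{i+1}$ have no common site. By (S2), the elements $z_0,\dots,z_i$ commute with $z_{i+1},\dots,z_{2m}$. Hence $\omega=0$. We show that $E_j=0$ for every free $j$. This is clear if $p_j=0$ or $q_j=0$. Otherwise $i=2j$, and any two consecutive elements among $z_{2j+1},\dots,z_{2m}$ share a site. Since $z_{2j+2}$ shares a site with $z_{2j+3}$, some site $\mu$ of $z_{2j+1}$ is not a site of $z_{2j+2}$. Then $\mu$ belongs to no other argument. So $E_j$ has $\mu$-weight $-1$ and vanishes by (S1). We call this the \emph{broken case}.

In the remaining case the $z_i$ are the consecutive edges of a path through $2m+2$ distinct sites. Let $\mu_j$ be the common site of $z_{2j}$ and $z_{2j+1}$. Then $p_j$ has $\mu_j$-weight $1$ and $q_j$ has $\mu_j$-weight $-1$. Non-consecutive $\zeta_i$ commute, so $\zeta_{i',i}$ does not depend on the bracketing. In particular $\omega=[q_j,p_j]$.

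Let $j<j'$ be free. Put $\zeta=\zeta_{j',j+1}$, $p=p_j$ and $q'=q_{j'}$, so that $p_{j'}=[\zeta,p]$ and $q_j=[q',\zeta]$. The element $\zeta$ has weight $1$ at $\mu_{j'}$, weight $-1$ at $\mu_j$, and weight $0$ elsewhere. By (S2) it commutes with $b$ and with the letters of $r$. With $A=[p,b]^r$ and $A'=[q',b]^r$ we get
\[ E_j=[q',\zeta]Av-p[A',\zeta]v,\qquad E_{j'}=q'[\zeta,A]v-[\zeta,p]A'v. \]
By (S1), $\zeta v=q'Av=pA'v=0$. So both expressions equal $q'\zeta Av+p\zeta A'v$.

\smallskip
(III) \emph{Gluing.} The open sets $\{\varphi_j\ne0\}$ cover $\operatorname{Spec}P_D$. By (II) and Lemma \ref{lem:LG}, the $E_j$ agree on their intersections. Hence, for each word length and each level, they glue to an element $E\in\cM_D$. In a split system, on arguments with $D\ne0$, the value of $E$ is that of $E_j$ for any free $j$.

\smallskip
(IV) \emph{The identities.} We claim that $E$ satisfies the following.
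\begin{itemize}
\item[-] $E$ vanishes if a factor of the word $r$ is replaced by a relation \eqref{R0}, or two adjacent factors by a relation $gg'-g'g-[g]\cdot g'$.
\item[-] $E$ satisfies (a), with $\omega$ in place of $e(w)$, and (b)--(e).
\end{itemize}
These are finitely many multilinear identities. Each says that a certain element of some $\cM_D$ is zero; we use two modules for (c), and $\fV=\fL$ for (e). By Lemma \ref{lem:LG} it suffices to check them in a split system, on arguments with $D\ne0$.

Choose $j$ free for all arguments of the identity. Then $j$ stays free when Lie monomials in the arguments other than the $z_i$ are substituted for the letters or applied to $v$. So we may replace $E$ by $E_j$ throughout. In the broken case all terms vanish. Otherwise write $p,q,\mu$ for $p_j,q_j,\mu_j$. The first group of identities is clear, since $r$ enters \eqref{Ej} only through the adjoint action.

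Let $\fL^\pm$ and $\fV^\pm$ be the subspaces of $\mu$-weight $\pm1$. The letters have $\mu$-weight $0$, so they preserve these subspaces. By \eqref{norm}, the weights of $h$ on them are among
\[ \fL^+:\ 2,0;\qquad \fL^-:\ 0,-2;\qquad \fV^+:\ \ell,\ell-2,\dots,2-\ell;\qquad \fV^-:\ \ell-2,\dots,-\ell. \]
Thus $\fL^\pm$ have two steps and $\fV^\pm$ have $\ell$ steps. The elements $p$ and $q$ lie in the upper steps of $\fL^+$ and $\fL^-$, while $[p,b]$ and $[q,b]$ lie in the lower steps. For $A=[p,b]$ or $A=[q,b]$ put $\Psi_A(r\ot v)=A^rv$. This vector lies in the highest step of $\fV^+$ or $\fV^-$, and
\begin{equation}\label{Psi}
E_j=q\,\Psi_{[p,b]}-p\,\Psi_{[q,b]},\qquad \Psi_A\,\tau(s)=s\,\Psi_A .
\end{equation}
Also $pv=qv=0$. We now check (a)--(e).

(a) We have $[\omega,b]v=[q,[p,b]]v-[p,[q,b]]v=E_j(1\ot v)$.

(b) Apply \eqref{steps} to the duals of $\fL^\pm$. It shows that $\kappa_1$, acting on the right, annihilates the lower steps of $\fL^\pm$. So $\Psi_A$ vanishes on $U_c\cK_1\ot N$. By \eqref{Psi} and \eqref{steps} for $\fV^\pm$, we have $\Psi_A\tau(\kappa_{\ell-1})=\kappa_{\ell-1}\Psi_A=0$.

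(c) For $v=v^1\ot v^2$, both $p$ and $q$ annihilate $v^1$ and $v^2$. Hence $E_j(r\ot v)=E_j(r\ot v^1)\ot v^2+v^1\ot E_j(r\ot v^2)$.

(d) By \eqref{Psi}, $s\cdot(y\Psi_A)=[s,y]\Psi_A$ for $y\in\fL$. By \eqref{steps}, $\kappa_1$ annihilates $p$ and $q$.

(e) Put $B=A^r$. Since $B$ lies in the lower of two steps, $[b',B]=0$ and $[a,[B,a']]=0$. The Jacobi identity then gives
\[ [B,[[a,b'],a']]=[[B,[a,b']],a']+[[B,[a',b']],a]. \]

\smallskip
(V) \emph{Conclusion.} For a large exponent $i$ the elements $D^iE$ are represented by formulas in $\cM$ which satisfy all identities of (IV) exactly, with $D^i\omega$ in place of $\omega$. Evaluate them in the system defined by $x\in J$, on the module $\mathbf{Int}(\Se^\ell)$, with $v=1$. For the other arguments take $e(z_0),f(z_1),e(z_2),\dots$ and $f(b)$.

By \eqref{R0}, the PBW theorem and the first group of identities, this defines $\eps^\ell$ on $U_{c+n+2}$. By \eqref{rules}, $D^i\omega$ evaluates to $e(w)$ for a Jordan polynomial $w$. The second sentence of (b) follows from the first, because $\cK_0=L_0$.

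It remains to see that $w$ is essential. Take for $J$ the symmetric matrices with rows indexed by $0,\dots,2m+1$. Let $x$ be diagonal with distinct entries, and let $z_i$ have entry $1$ in positions $(i,i+1)$ and $(i+1,i)$ and $0$ elsewhere. Then $D$ acts by a nonzero scalar, and $w$ has a nonzero entry in position $(0,2m+1)$.
\end{proof}

\section{The structure of $\Se^n(J)$}\label{sec:str}

In this section $J$ is arbitrary and $n\ge1$. Given an ideal $I_0$ of $J$, iterated comultiplication gives homomorphisms
\[ \Delta_a\colon\Se^n(J)\to R^{\ot a}\ot\Se^{n-a}(J/I_0),\qquad0\le a\le n. \]

\subsection{Theorem}\label{thm:main}
(a) \emph{For every $\Se^n(J)$-module $N$, the kernel of $N\to(R\ot\Se^{n-1})\ot_{\Se^n}N$ is a union of submodules, each of which is a module over $\Se^n(J/I)$ for some large ideal $I$. If $J$ is finitely generated, one large ideal $I$ works for the whole kernel and for all $N$.}

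(b) \emph{Let $I_0$ be a large ideal and $c\ge0$. There is a large ideal $I$ such that for every $u\in IR_c$ there exists $\hat u\in\Se^n(J)$ with}
\[ \Delta_a(\hat u)=\sym_a(u)\ot1\quad\text{for }0\le a\le n. \]
\emph{If $J$ is finitely generated, $I$ can be chosen so that this holds for all $u\in IR$.}

\begin{proof}
(a) The kernel is the union of the spaces $N[c]=\{v:1\ot v\in Q_c\}$. These are submodules, since $Q_c$ is stable under $\sigma+\tau$. By Proposition \ref{prop:key}(a),(b), all elements $[e(w),f(b)]$ annihilate $N[c]$.

The space of all $y\in J$ with $[e(y),f(J)]N[c]=0$ is $L_0$-stable, hence an ideal. So it contains the ideal $I$ generated by the values of $w$. This ideal is large, and $L_0^IN[c]=0$. If $J$ is finitely generated, then by Lemma \ref{lem:unif} the kernel equals $N[c]$ for some $c$ independent of $N$.

(b) Say that $u\in R$ \emph{lifts} if $\hat u$ exists. If $u$ lifts and $s\in L_0$, then $[s,u]$ lifts to $[s,\hat u]$. Let $I$ be the space of all $y\in J$ such that $ybr$ lifts for all $b\in J$ and $r\in R_c$. The product $ybr$ is the image of $e(y)\ot f(b)\ot r$ under an $L_0$-equivariant map, and $R_c$ is stable under $\ad L_0$. Hence $I$ is $L_0$-stable, so it is an ideal.

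By Proposition \ref{prop:key}(b),(c), we have
\[ \Delta_a\eps^n(r)=\sym_a(wbr)\ot1+1\ot\eps^{n-a}(r). \]
The last term vanishes in $\Se^{n-a}(J/I_0)$ if $z_0\in I_0$. Let $w_0$ be an essential identity of $J/I_0$ without constant term, in new variables. Then $I$ contains all values of the essential polynomial $w(x,w_0,z_1,\dots,z_{2m})$. So $I$ is large. The last claim follows from Lemma \ref{lem:fg}(b).
\end{proof}

\subsection{Corollary}\label{cor:iso}
\emph{If $J$ has no nonzero PI quotient, comultiplication is an isomorphism $\Se^n(J)\to\TS^n(R)$.}

\begin{proof}
The only large ideal is $J$. Apply Theorem \ref{thm:main}(a) to $N=\Se^\ell$, where $\ell\ge1$. The kernel of $\Se^\ell\to R\ot\Se^{\ell-1}$ is annihilated by $h$, which acts as $\ell$. So this map is injective, and by induction so is $\Se^n\to R^{\ot n}$. The image lies in $\TS^n(R)$. By Theorem \ref{thm:main}(b) it contains $\sym_n(R)$, which generates $\TS^n(R)$.
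\end{proof}

\subsection{Corollary}\label{cor:K}
\emph{Let $K$ be the kernel of $J\to R$. For every $u\in K$ there is a large ideal $I$ with $\{I\,J\,u\}=0$. If $J$ is finitely generated, there is a large ideal $I$ with $\{I\,J\,K\}=0$. If $J$ has no nonzero PI quotient, then $J$ is special.}

\begin{proof}
The element $h(u)\in\Se^2$ maps to $u\ot1+1\ot u=0$ in $R\ot R$. By Theorem \ref{thm:main}(a), we have $L_0^I\,h(u)=0$ in $\Se^2$ for a large ideal $I$, which is independent of $u$ if $J$ is finitely generated. Apply this to the vector $1$ of the bimodule $J$.
\end{proof}

In particular, a simple Jordan algebra is special or PI, as is known from \cite{Zel}.

\section{Irreducible representations}\label{sec:irr}

In this section $J$ is generated by $x_1,\dots,x_d$, and $\kk$ is uncountable. So Schur's lemma holds for irreducible modules over algebras of countable dimension.

\subsection{Facts on PI algebras}\label{PIfacts}
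Let $J'$ be a finitely generated Jordan PI algebra. The following results hold over any field of characteristic $0$. See \cite{KuS} for a survey of the first three.
\begin{enumerate}
\item[(P1)] The multiplication algebra $M(J')$ is PI, and the nil radical of $J'$ is nilpotent \cite{Med}.
\item[(P2)] If the nil radical is zero, $J'$ is a subdirect product of central orders in finite-dimensional central simple Jordan algebras \cite{Zel}.
\item[(P3)] If $J'$ is special, every associative envelope of $J'$ is PI \cite{She}.
\item[(P4)] A semiprime associative PI algebra whose centre is a field is simple and finite-dimensional over its centre \cite{Row}.
\end{enumerate}
An \emph{evaluation module} of level $\ell$ is an irreducible $\Se^\ell(J)$-module which factors through $\Se^\ell(J/I_0)$, with $J/I_0$ finite-dimensional and semisimple. These are the tops of the tensor products of finite-dimensional irreducible modules over the simple Lie algebras $L(J/\mathfrak n)$, where $\mathfrak n$ runs through distinct maximal ideals of finite codimension.

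\subsection{Proposition}\label{prop:PI}
\emph{Let $C$ be an associative algebra of countable dimension, and let $Y$ be an irreducible $C\ot\Se^\ell(J/I)$-module, where $I$ is large. Then $Y$ is the tensor product of an irreducible $C$-module and an evaluation module.}

\begin{proof}
We may assume $\ell\ge1$. Let $V$ be the irreducible $C\ot\mathrm U(L)$-module of level $\ell$ with top $Y$. Since $V$ is determined by $Y$, an ideal $A$ with $L_0^AY=0$ satisfies $L^AV=0$. After dividing $J$ by the ideal $\{y:e(y)V=0\}$, we may assume that $J$ is PI and that $e(J)$ acts faithfully on $V$. We show that $J$ is then finite-dimensional and semisimple. This suffices, because $\Se^\ell$ is then finite-dimensional \cite[4.15]{MNS}, so that its image in $\operatorname{End}Y$ is a matrix algebra. Put $\delta_i=\ad e(x_i)$ for $0\le i\le d$.

\smallskip
(I) \emph{An ideal $A$ with $A\circ A=0$ is zero.} We have $[L^A,L^A]\subset[e(A),f(A)]$, and this space is central in $L$. So $[e(u),f(u')]$ acts by a scalar for $u,u'\in A$. The scalar is $0$ because $e(u)$ is nilpotent. Hence $L^A$ generates a commutative algebra $B$ of operators on $V$, on which the $\delta_i$ act as derivations.

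In $B$ we have $e(A)^{\ell+1}=f(A)^{\ell+1}=0$. Applying $\delta_i^{\ell+1}$ to the second equation shows that $(\delta_if(A))^{\ell+1}\subset f(A)B$. By Lemma \ref{lem:fg}(a), $L^A$ therefore generates a nilpotent ideal of $B$. So the submodule $L^AV$ is proper, hence zero.

\smallskip
(II) \emph{The nil radical $A$ of $J$ is zero.} By (P1), $A$ is nilpotent. Hence $\fb=f(A)\oplus[e(A),f(A)]\oplus e(A)$ is a nilpotent ideal of $L^A$. In characteristic $0$, the sum of a solvable ideal and its image under a derivation is a solvable ideal. So $L^A=\fb+\sum_i\delta_i\fb$ is solvable.

If $A\ne0$, take the last term of the derived series of $L^A$ whose component $e(A')$ of weight $2$ is nonzero. This term is an ideal of $L$, so it contains $h(A')$. Then $A'$ is an ideal with $A'\circ A'=0$, contradicting (I).

\smallskip
(III) \emph{Every element $z$ of the centre of $J$ is algebraic of degree at most $\ell$.} For $y\in J$ put
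\[ \chi_y(t)=\exp\Bigl(\textstyle\sum_{j\ge1}(-1)^{j-1}h(y^j)t^j/j\Bigr). \]
By \ref{ex:S}(c), this series acts on $Y$ as the polynomial $\prod_{i=1}^\ell(1+\xi_it)$.

The brackets $[h(y),h(z^j)]$ are central in $L$, so they act by scalars. With $\delta=\ad h(y)$ we get $\delta\chi_z=c(t)\chi_z$ on $Y$, for some $c(t)\in t\,\kk[[t]]$. Then $c(t)^{\ell+1}\chi_z=\delta^{\ell+1}\chi_z$ has degree at most $\ell$, which forces $c(t)=0$. Since $h(J)$ generates $L_0$, the $h(z^j)$ act on $Y$ by scalars.

So there are $\xi_i\in\kk$ such that $h(z^j)=\sum_i\xi_i^j$ on $Y$. For $u=\prod_i(z-\xi_i)$ we get $h(u^j)Y=0$ for all $j\ge1$. Differentiate the coefficient of $t^{\ell+1}$ in $\chi_{u+\theta y}(t)$ at $\theta=0$. This gives $h(u^\ell\circ y)Y=0$ for all $y\in J$. By \eqref{rules}, the ideal $A=u^\ell\circ J$ satisfies $L_0^AY=0$. Hence $u^\ell=0$, and $u=0$ by (II).

\smallskip
(IV) By (II), (P1) and (P2), the algebra $M(J)$ is semiprime and PI. Its centre consists of the multiplications by central elements of $J$. By (II) and (III), it is a finite product of copies of $\kk$. So $M(J)$ is finite-dimensional by (P4). Hence so is $J$, and $J$ is semisimple by (II).
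\end{proof}

\subsection{Definition (Modules of infinite type)}\label{def:inf}
An irreducible $\TS^a(R)$-module $N'$ is \emph{of infinite type} if $\TS^a(\fa)N'\ne0$ for every ideal $\fa\subset R$ of finite codimension. For $a=0$ we take $N'=\kk$. For $a=1$ the condition means that $N'$ is infinite-dimensional.

We recall the relation with $R^{\ot a}$-modules. Let $\mathcal G=R^{\ot a}\rtimes\mathfrak S_a$, and let $\eta$ be the averaging idempotent of the symmetric group, so that $\eta\mathcal G\eta\cong\TS^a(R)$. The irreducible $\TS^a(R)$-modules are the nonzero spaces $\eta Z$ with $Z$ an irreducible $\mathcal G$-module. If $Y$ is an irreducible $R^{\ot a}$-module, the induced $\mathcal G$-module $\tilde Y$ is semisimple of finite length, and $\eta\tilde Y\cong Y$. Every irreducible $Z$ occurs in some $\tilde Y$.

Hence $Y$ is a finite direct sum of irreducible $\TS^a(R)$-modules $N'$, and every irreducible $\TS^a(R)$-module arises in this way. Moreover, for an ideal $\fa$ of $R$, we have $\TS^a(\fa)N'\ne0$ if and only if $\fa^{\ot a}Y\ne0$. This holds if and only if $\fa$ acts nontrivially on $Y$ in each of the $a$ factors.

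Thus $N'$ is of infinite type if and only if no factor of $R^{\ot a}$ acts on $Y$ through a finite-dimensional quotient. In that case Proposition \ref{prop:PI} with $\ell=1$ gives
\begin{equation}\label{inf}
\TS^a(IR)N'\ne0\quad\text{for every large ideal }I.
\end{equation}

\subsection{Theorem}\label{thm:class}
\emph{Let $J$ be a finitely generated Jordan algebra over an uncountable algebraically closed field of characteristic $0$. Consider triples $(a,N',N'')$, where $0\le a\le n$, $N'$ is an irreducible $\TS^a(R)$-module of infinite type, and $N''$ is an evaluation module of level $n-a$. Then}
\[ (a,N',N'')\longmapsto N'\ot N'' \]
\emph{induces a bijection from the isomorphism classes of such triples to the isomorphism classes of irreducible $\Se^n(J)$-modules.}

\begin{proof}
\emph{Irreducibility.} We may assume $a\ge1$. Let $I_0$ be an ideal of finite codimension such that $N''$ factors through $J/I_0$. Take $I$ as in Theorem \ref{thm:main}(b), and put $\fa=IR$. For $u\in\fa$, the element $\hat u$ acts on $N'\ot N''$ as $\sym_a(u)\ot1$. Hence the image of $\Se^n$ contains that of $\TS^a(\fa)\ot1$.

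By \eqref{inf}, the ideal $\TS^a(\fa)$ acts irreducibly on $N'$, with scalar endomorphisms only. So every submodule has the form $N'\ot Z$. Since $s\in L_0$ acts as $s\ot1+1\ot s$, the subspace $Z$ is a submodule of $N''$. Thus $N'\ot N''$ is irreducible.

\smallskip
\emph{Uniqueness.} Let $\vartheta\colon N_1'\ot N_1''\to N_2'\ot N_2''$ be an isomorphism, and choose $I_0$ for both $N_i''$. Let $u\in\fa$. Newton's formula for the $j$-th elementary symmetric function, applied to the lifts of $u,u^2,\dots$, gives an element of $\Se^n$. It acts on $N_i'\ot N_i''$ as zero if $j>a_i$, and as $u^{\ot a_i}\ot1$ if $j=a_i$. By \eqref{inf} we get $a_1=a_2=:a$, and $\vartheta$ commutes with $\TS^a(\fa)\ot1$.

Since $\TS^a(\fa)N_1'=N_1'$, the map $\vartheta$ commutes with all of $\TS^a(R)\ot1$. So $\vartheta=\vartheta'\ot\vartheta''$, with $\vartheta'$ an isomorphism of $\TS^a(R)$-modules. It follows that $\vartheta''$ commutes with $L_0$.

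\smallskip
\emph{Existence.} Let $N$ be irreducible. Choose $a$ maximal such that $N$ embeds in an irreducible $R^{\ot a}\ot\Se^{n-a}$-module $\tilde N$. Suppose $a<n$, and form $F(\tilde N)$ with respect to $\Se^{n-a}$. This is a cyclic $R^{\ot(a+1)}\ot\Se^{n-a-1}$-module generated by the image of $\tilde N$. If it were nonzero, $\tilde N$ would embed in one of its irreducible quotients, contradicting maximality. So $F(\tilde N)=0$. By Theorem \ref{thm:main}(a), $\Se^{n-a}$ acts on $\tilde N$ through a PI quotient of $J$.

By Proposition \ref{prop:PI}, we therefore have an embedding $N\subset Y\ot N''$, where $Y$ is an irreducible $R^{\ot a}$-module and $N''$ is an evaluation module. This is also true if $a=n$. Now take such an embedding with $a$ minimal.

Suppose that one factor of $R^{\ot a}$ acts on $Y$ through a finite-dimensional quotient. Then $Y=Y'\ot Y''$ with $Y''$ finite-dimensional. The module $Y''\ot N''$ factors through a finite-dimensional quotient of $J$, so by Proposition \ref{prop:PI} its composition factors are evaluation modules. Then $N$ embeds in the tensor product of $Y'$ with one of them, contradicting minimality.

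By \ref{def:inf}, $Y$ is thus a finite direct sum of modules $N'$ of infinite type. Each $N'\ot N''$ is irreducible, and $N$ is isomorphic to one of them.
\end{proof}

\subsection{Examples}\label{ex:class}
(a) For $n=2$, the irreducible unital bimodules of $J$ are:
\begin{itemize}
\item[-] the finite-dimensional evaluation bimodules;
\item[-] the tensor products of an infinite-dimensional and a finite-dimensional irreducible $R$-module;
\item[-] the irreducible $\TS^2(R)$-modules of infinite type.
\end{itemize}

(b) Let $(L',\mathfrak g)$ be a finitely generated Lie algebra graded by $\mathrm A_{2m-1}$, $\mathrm B_m$, $\mathrm C_m$, $\mathrm D_m$ or $\mathrm E_7$. Then $\mathfrak g$ contains an $\lsl_2$-triple whose element $h$ takes only the values $0,\pm2$ on the roots. By \cite[3.3(c)]{MNS} this triple makes $L'$ an $\mathrm A_1$-graded Lie algebra. So $L'$ is a central quotient of $L(J)$ for a finitely generated $J$. Every irreducible integrable $L'$-module with bounded weights therefore occurs in Theorem \ref{thm:class}.

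\section{Free Jordan algebras}\label{sec:free}

In this section $J$ is the free Jordan algebra on $d$ generators, and $\kk$ need not be uncountable. Then $R$ is the free associative algebra on the same generators. We write $y\mapsto\bar y$ for the map $J\to R$. Its image $\bar J$ is the free special Jordan algebra, and its kernel $K$ is the ideal of s-identities.

\subsection{Theorem}\label{thm:free}
\emph{There are a large ideal $I'$ of $J$ and a $*$-stable ideal $\fb$ of $R$ such that $y\mapsto\bar y$ maps $I'$ bijectively onto $\{u\in\fb:u^*=u\}$. In particular $I'\cap K=0$, and $J$ is a subdirect product of $\bar J$ and the PI algebra $J/I'$.}

\begin{proof}
(I) \emph{A bimodule of lifts.} Let $L_0$ act on $\Hom_\kk(R,J)$ by $(s\phi)(r)=s\cdot\phi(r)-\phi(rs^*)$. Then $h$ acts as $1$. Let $\cE$ be the space of pairs $\xi=(u,\phi)\in R\times\Hom_\kk(R,J)$ such that
\[ \cK_1\phi=0\qquad\text{and}\qquad\overline{\phi(r)}=ur+r^*u^*\quad(r\in R). \]
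The rules $s\xi=(su,s\phi)$ and $\xi r=(ur,\phi(r\,\cdot))$ make $\cE$ an $R$-bimodule, and $\xi\mapsto u$ is a bimodule map.

Put $k=d+3$, and apply Proposition \ref{prop:key} with $n=2$, $c=2(k+2)$, $b=1$ and $N=J$. By Lemma \ref{lem:unif}, the restriction of $\eps$ to $U_k\ot J$ induces a linear map $\eps\colon F(J)\to J$. Put $\phi(r)=\eps(r\ot1)$ for $r\in R$. Since $R=R_{d+1}$, parts (b) and (c) of the proposition give $\overline{\phi(r)}=\bar wr+r^*\bar w$.

Part (e) with $a'=e$ and $b'=f$ gives $\eps(r\ot y)=\phi(r\bar y)$. The map $r\ot y\mapsto r\bar y$ takes $\tau(s)$ to right multiplication by $s^*$. So part (d) gives $\cK_1\phi=0$. Thus $(\bar w,\phi)\in\cE$ for every value $w$ of the polynomial.

\smallskip
(II) \emph{A pairing.} For $\xi=(u,\phi)$ and $\xi'=(u',\phi')$ in $\cE$, put $\langle\xi,\xi'\rangle=\phi(u'^*)\in J$. Its image in $R$ is $uu'^*+u'u^*$. For $s\in L_0$ and $r\in R$ we have
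\begin{equation}\label{pair}
s\cdot\langle\xi,\xi'\rangle=\langle s\xi,\xi'\rangle+\langle\xi,s\xi'\rangle,\qquad\langle\xi r,\xi'\rangle=\langle\xi,\xi'r^*\rangle.
\end{equation}
The form $\delta(\xi,\xi')=\langle\xi,\xi'\rangle-\langle\xi',\xi\rangle$ also satisfies \eqref{pair}, and it takes values in $K$. Hence $\cE'=\{\xi:\delta(\xi,\cE)=0\}$ is a sub-bimodule of $\cE$.

By Corollary \ref{cor:K} there is a large ideal $I$ with $I\circ K=0$. For $y\in I$, \eqref{pair} gives $\delta(\bar y\xi,\xi')=-\delta(\xi,\bar y\xi')$. Apply this twice to $y$ and once to $y^2$:
\[ \delta(\bar y^2\xi,\xi')=\delta(\xi,\bar y^2\xi')=-\delta(\bar y^2\xi,\xi'). \]
So $\bar y^2\cE\subset\cE'$. The image $\fa$ of $\cE'$ in $R$ is therefore an ideal containing all $\bar y^2\bar w$ with $y\in I$.

\smallskip
(III) \emph{The ideal $I'$.} On $\cE'$ the pairing is symmetric, and it depends on $\xi'$ only through $u'$. So it depends only on $(u,u')$. By \eqref{pair} it defines a linear map
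\[ \Theta\colon\fa\ot_R\fa^*\to J,\qquad u\ot u'^*\mapsto\langle\xi,\xi'\rangle. \]
Right ideals of a free associative algebra are free modules \cite{Coh}. Hence multiplication identifies $\fa\ot_R\fa^*$ with the ideal $\fb=\fa\fa^*$. For $u\in\fb$ we have $\Theta(u^*)=\Theta(u)$ and $\overline{\Theta(u)}=u+u^*$.

By \eqref{pair}, $I'=\Theta(\fb)$ is $L_0$-stable, so it is an ideal. It maps onto the symmetric elements of $\fb$. If $\Theta(u)\in K$, then $u^*=-u$, and so $\Theta(u)=0$. Thus $I'\cap K=0$.

Finally, $\fb$ contains the symmetric elements $\bar y^2\bar w^2\bar y^2$ with $y\in I$. Take for $y$ the values of an essential identity of $J/I$, in new variables. Since free associative algebras have no zero divisors, we see that $I'+K$ is large. As $I\circ(I'+K)\subset I'$, the product of essential identities of $J/I$ and $J/(I'+K)$, in disjoint variables, is an essential identity of $J/I'$.
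\end{proof}

\subsection{Corollary}\label{cor:free}
\emph{The nil radical of the free Jordan algebra $J$ on $d$ generators is nilpotent. There is a constant $\gamma$ such that}
\[ \dim K_\nu=O(\nu^\gamma)\qquad\text{and}\qquad\dim J_\nu=\tfrac12\bigl(d^\nu+d^{\lceil\nu/2\rceil}\bigr)+O(\nu^\gamma). \]

\begin{proof}
The nil radical lies in $K$. So it embeds in the nil radical of $J/I'$, which is nilpotent by (P1).

By Shirshov's height theorem, a finitely generated associative PI algebra has polynomial growth \cite{Row}. The algebra $M(J/I')$ is PI by (P1), and it is generated by the multiplications by the $x_i$ and the $x_i\circ x_j$ \cite{Jac}. Hence $J/I'$ has polynomial growth. Since $K$ embeds in $J/I'$, the dimensions $\dim K_\nu$ are polynomially bounded.

The algebra $R/\fb$ is an associative envelope of a special quotient of $J/I'$. So it is PI by (P3), and it has polynomial growth. Let $H$ be the space of symmetric elements of $R$. By Theorem \ref{thm:free} we have $H\cap\fb\subset\bar J$. Hence $\dim H_\nu-\dim\bar J_\nu$ is polynomially bounded as well. Since $\dim H_\nu=\frac12(d^\nu+d^{\lceil\nu/2\rceil})$, the result follows.
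\end{proof}

\begin{thebibliography}{MNS}

\bibitem[AG]{AG} B.~Allison and Y.~Gao, \emph{Central quotients and coverings of Steinberg unitary Lie algebras}, Canad. J. Math. 48 (1996), 449--482.

\bibitem[CFK]{CFK} V.~Chari, G.~Fourier and T.~Khandai, \emph{A categorical approach to Weyl modules}, Transform. Groups 15 (2010), 517--549.

\bibitem[CP]{CP} V.~Chari and A.~Pressley, \emph{Weyl modules for classical and quantum affine algebras}, Represent. Theory 5 (2001), 191--223.

\bibitem[Coh]{Coh} P.~M.~Cohn, \emph{Free rings and their relations}, 2nd ed., Academic Press, 1985.

\bibitem[DH]{DH} V.~Dotsenko and I.~R.~Hentzel, \emph{On the conjecture of Kashuba and Mathieu about free Jordan algebras}, preprint, 2025.

\bibitem[For]{For} E.~Formanek, \emph{Central polynomials for matrix rings}, J. Algebra 23 (1972), 129--132.

\bibitem[Jac]{Jac} N.~Jacobson, \emph{Structure and representations of Jordan algebras}, Amer. Math. Soc., 1968.

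\bibitem[KM]{KM} I.~Kashuba and O.~Mathieu, \emph{On the free Jordan algebras}, Adv. Math. 383 (2021), 107690.

\bibitem[KS]{KS} I.~Kashuba and V.~Serganova, \emph{On the Tits--Kantor--Koecher construction of unital Jordan bimodules}, J. Algebra 481 (2017), 420--463.

\bibitem[KuS]{KuS} E.~N.~Kuzmin and I.~P.~Shestakov, \emph{Non-associative structures}, in: Algebra VI, Encyclopaedia Math. Sci. 57, Springer, 1995.

\bibitem[LM1]{LM1} M.~Lau and O.~Mathieu, \emph{Jordan algebras and weight modules}, arXiv:2312.16766.

\bibitem[LM2]{LM2} M.~Lau and O.~Mathieu, \emph{Free Jordan algebras and representations of $\widehat{\lsl}_2(J)$}, arXiv:2502.07348.

\bibitem[MNS]{MNS} N.~Manning, E.~Neher and H.~Salmasian, \emph{Integrable representations of root-graded Lie algebras}, J. Algebra 500 (2018); arXiv:1509.06784.

\bibitem[Mar]{Mar} W.~S.~Martindale III, \emph{Jordan homomorphisms onto nondegenerate Jordan algebras}, J. Algebra 133 (1990), 500--511.

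\bibitem[MZ]{MZ} K.~McCrimmon and E.~Zelmanov, \emph{The structure of strongly prime quadratic Jordan algebras}, Adv. Math. 69 (1988), 133--222.

\bibitem[Med]{Med} Yu.~A.~Medvedev, \emph{Representations of finitely generated Jordan PI-algebras}, Izv. Akad. Nauk SSSR Ser. Mat. 52 (1988), 64--78.

\bibitem[Row]{Row} L.~H.~Rowen, \emph{Polynomial identities in ring theory}, Academic Press, 1980.

\bibitem[Sel]{Sel} G.~B.~Seligman, \emph{Rational constructions of modules for simple Lie algebras}, Contemp. Math. 5, Amer. Math. Soc., 1981.

\bibitem[She]{She} I.~P.~Shestakov, \emph{Finitely generated special Jordan and alternative PI-algebras}, Mat. Sb. 122 (1983), 31--40.

\bibitem[Zel]{Zel} E.~I.~Zelmanov, \emph{On prime Jordan algebras II}, Sibirsk. Mat. Zh. 24 (1983), 89--104.

\end{thebibliography}

\end{document}
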